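\documentclass[a4paper,12pt,reqno]{amsart}
\usepackage{amsthm,amsfonts,amssymb}
\usepackage{hyperref}
\usepackage[a4paper,top=2cm,bottom=2cm,left=2.5cm,right=2.5cm]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\Mel}{\mathsf{M}}
\newcommand{\ms}{\mathrm{SS}}

\begin{document}

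\title[The metric Zariski conjecture for isolated singularities]
{The metric Zariski multiplicity conjecture for isolated singularities up to dimension seven}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the multiplicity of an isolated hypersurface singularity in $\C^n$ is invariant under ambient bi-Lipschitz homeomorphisms for $n\leq 7$. This was known for $n\leq 4$. For $3\leq n\leq 6$ we prove more: every ambient bi-Lipschitz homeomorphism $h$ taking one isolated singularity $\{f=0\}$ to another $\{g=0\}$ satisfies $|g\circ h|\approx |f|$. The proofs do not reduce the problem to the tangent cones. They compare $f$ and $g$ on all small balls near the origin, by means of a perverse sheaf graded by the size of the defining function.
\end{abstract}

\maketitle

\section{Introduction}

In 1971, O. Zariski \cite{Z} asked whether two reduced hypersurface germs in $(\C^n,0)$ with the same embedded topological type have the same multiplicity. Counterexamples with isolated singularities were announced in 2026, already in $\C^4$ \cite{OAI}. The \emph{metric Zariski multiplicity conjecture} asserts that the answer is positive when the ambient homeomorphism is bi-Lipschitz.

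For curves, the metric determines the multiplicity even without an ambient homeomorphism. This goes back to F. Pham and B. Teissier \cite{PT}, and A. Fernandes, J. E. Sampaio and J. P. Silva \cite{FSS} showed that H\"older exponents close to $1$ are enough. For surfaces, bi-Lipschitz invariance was proved in \cite{FS} and \cite{BFS}. It fails for general analytic sets of dimension three \cite{BFSV}. The best result on the conjecture is the following.

\begin{theorem}[Sampaio \cite{S26}]
The metric Zariski multiplicity conjecture holds when every irreducible component of the tangent cone has a singular locus of dimension at most two. In particular, it holds for $n\leq 4$.
\end{theorem}

The proofs in \cite{FS,BFS,S26} pass to the tangent cones and recover their degrees from their topology. An isolated singularity can have any hypersurface cone as its tangent cone, so this method gains nothing from the singularity being isolated, and it stops at $n=4$. The goal of this paper is to go further by using the smoothness of the hypersurface near the singular point. We write $m(f)$ for the order of $f$ at $0$.

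\begin{theorem}\label{thmA}
Let $f,g\colon(\C^n,0)\to(\C,0)$ be holomorphic germs with isolated critical points, and let $h\colon(\C^n,0)\to(\C^n,0)$ be a germ of bi-Lipschitz homeomorphism with $h(f^{-1}(0))=g^{-1}(0)$.
\begin{itemize}
\item[i)] If $n\leq 7$, then $m(f)=m(g)$.
\item[ii)] If $3\leq n\leq 6$, there is $C>0$ such that $C^{-1}|f|\leq |g\circ h|\leq C|f|$ near $0$.
\end{itemize}
\end{theorem}

Nothing is assumed about the tangent cones or the Lipschitz constants, and $h$ need not be subanalytic. Inequalities as in ii) imply at once that the multiplicities agree; compare \cite{RT}. Here they are deduced from a hypothesis on the zero sets alone.

Theorem \ref{thmA} is a case of a result valid in every dimension (Theorem \ref{main}): if the degree is a bi-Lipschitz invariant of hypersurface cones which depend on $m$ variables, then the conjecture holds for isolated singularities in $m+2$ variables, and in $m+3$ variables when $m$ is even.

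Let us describe the proof. On an infinitesimal ball, the twisted cohomology of the complement of $f^{-1}(0)$ gives a perverse sheaf which is preserved by $h$. It splits according to finitely many \emph{critical levels} of $|f|$, and the rate at which a level varies with the radius of the ball can be read from a monodromy. A parity argument with this splitting gains one dimension (Lemma \ref{parity}). A descent along the lowest critical level gains two more (Lemma \ref{descent}).

Critical levels are a version, for arbitrary small balls, of Teissier's polar invariants \cite{T77}, and Lemma \ref{positive} is modelled on his inequalities between the Milnor numbers of plane sections \cite{T73}. Limits of rescaled bi-Lipschitz maps are used as in \cite{S16}. The scales of vanishing cycles were used for Brieskorn--Pham singularities in \cite{FMS}.

\section{Preliminaries}

Fix a nonprincipal ultrafilter $\cU$ on $\mathbb N$, and let $K$ be the corresponding ultrapower of $\C$. Constant sequences are called \emph{standard}. For nonnegative elements of the ultrapower of $\R$, we write $u\lesssim v$ if $u\leq Cv$ for a standard $C$, $u\approx v$ if $u\lesssim v\lesssim u$, and $u\ll v$ if $u/v$ is infinitesimal. We use the same symbols for germs of functions. The $\approx$-classes of positive elements are called \emph{orders}; they form a divisible ordered group. A \emph{monomial} is a function $\rho\mapsto\kappa\rho^q$ of orders, with $q\in\Q$.

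A statement holds \emph{for slow $\varepsilon$} if it holds for all infinitesimals larger than some positive infinitesimal. By overspill, this is the case for every internal statement that is true for all small standard $\varepsilon>0$. Notice that
\begin{equation}\label{slow}
\kappa\gtrsim 1\ \text{ and }\ \kappa\varepsilon^{p}\lesssim\varepsilon^{p'}\ \text{for slow }\varepsilon\quad\Longrightarrow\quad \kappa\approx1\ \text{ and }\ p\geq p'.
\end{equation}

A variety over $K$ is a sequence of complex varieties of bounded degree. It has a limit along $\cU$ in the Chow variety. The support of this limit cycle is the set of standard parts of points of the variety.

For a uniformly bounded sequence of complexes of sheaves $\cF_i$ on a manifold, put $\lim\cF_i=\varinjlim_{I\in\cU}\prod_{i\in I}\cF_i$, with derived products. For $Q$ compact,
$$H^*(Q,\lim\cF_i)=\varinjlim_{O\supset Q}\ \prod\nolimits_{\cU}H^*(O,\cF_i),$$
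where $O$ is open and $\prod_\cU$ is the ultraproduct. Hence limits commute with proper direct images, and with homeomorphisms that converge locally uniformly together with their inverses. We denote the microsupport \cite{KS} by $\ms$.

\begin{lemma}\label{limits}
\begin{itemize}
\item[i)] $\ms(\lim\cF_i)\subset\lim\ms(\cF_i)$.
\item[ii)] If an affine subspace $E$ is non-characteristic for $\lim\ms(\cF_i)$, then $(\lim\cF_i)|_E=\lim(\cF_i|_E)$.
\item[iii)] Let $Y_i$ be smooth closed subvarieties of $\C^n\times\C^*$ of dimension $n$ and bounded degree. Then $\lim(\F_2)_{Y_i}[n]$ is perverse, and its characteristic cycle is the limit of the conormal varieties of the $Y_i$.
\end{itemize}
\end{lemma}

\begin{proof}
If all the $\ms(\cF_i)$ avoid a fixed open set, the test sets of \cite[Proposition 5.1.1]{KS} can be chosen independently of $i$. This gives i). In ii), by non-characteristic deformation \cite[Proposition 2.7.2]{KS}, $\cF_i$ has the same cohomology on a small ball of $E$ as on a thin lens-shaped neighbourhood of this ball, and the neighbourhood is independent of $i$.

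In iii), the limit of the conormal varieties is a conic algebraic Lagrangian. So the limit complex is constructible, by i), \cite[Theorem 8.5.5]{KS} and the Milnor--Thom bound for the stalks. Its Morse group at a generic covector is computed on a fixed pair of small sets. For $\cU$-almost all $i$, this is the sum of the Morse groups of a holomorphic function on $Y_i$ at the nearby critical points. It is therefore concentrated in the middle degree, and its dimension is the multiplicity of the limit cycle. Now apply \cite[Theorem 10.3.12]{KS}.
\end{proof}

Let $T$ be an indeterminate, let $\Lambda$ be the ultrapower of $\F_2(T)$, and let $\cT$ be the rank one local system on $\C^*$ with monodromy $T$. If $\mathcal E$ is a locally constant complex of finite rank over $\F_2$, its monodromy has roots of unity as eigenvalues, so
\begin{equation}\label{acyclic}
H^*(\C^*,\mathcal E\otimes\cT)=H_c^*(\C^*,\mathcal E\otimes\cT)=0.
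\end{equation}

\section{Complex cones}

In this section $\psi\colon\C^n\to\C^n$ is a homeomorphism with $\psi(0)=0$. A function or a complex of sheaves is \emph{conic} if it is constructible for an algebraic stratification invariant under $\C^*$.

\begin{lemma}\label{euler}
If $\varphi'$ and $\varphi=\varphi'\circ\psi$ are conic functions on $\C^n\setminus\{0\}$, then $\int_{\PP^{n-1}}\varphi\,d\chi=\int_{\PP^{n-1}}\varphi'\,d\chi$.
\end{lemma}

\begin{proof}
For an irreducible cone $Z$ of dimension $e$, let $\iota_Z(z)$ be the Euler characteristic of the local intersection cohomology $IH^*_z(Z)$. By hard Lefschetz \cite{BBD}, $IH^*_0(Z)$ is the primitive part of $IH^*(\PP Z)$. Thus
$$\int_{\PP^{n-1}}\iota_Z\,d\chi=\sum_{i<e}(-1)^i(e-i)\dim IH^i_0(Z).$$
Both $\iota_Z$ and this number are topological invariants \cite{GM}. The map $\psi$ matches the irreducible components of the closures of the supports of $\varphi$ and $\varphi'$ \cite[Lemma A.8]{GL}. Subtracting multiples of the corresponding functions $\iota_Z$ lowers the dimension of the support, and we conclude by induction.
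\end{proof}

Case i) of the next lemma is the argument of \cite{S26}, adapted to products with a linear space. Case ii) yields the invariance of multiplicity two, which is due to Fernandes, Jelonek and Sampaio (see \cite[Introduction]{S26}).

\begin{lemma}\label{degree}
Let $W$ and $W'=\psi(W)$ be irreducible hypersurface cones of degrees $d$ and $d'$. Then $d=d'$ in each of the following cases:
\begin{itemize}
\item[i)] each of them is invariant under translation by a subspace of codimension at most $4$;
\item[ii)] $d'\leq2$.
\end{itemize}
\end{lemma}

\begin{proof}
For $z\in W$, let $1-\nu(z)$ be the Euler characteristic of the Milnor fibre of $W$ at $z$. Since $W$ is irreducible, $\psi$ preserves the infinite cyclic covering of the complement, and so it preserves $\nu$ \cite{Le}. Put $e_n(d)=(1-(1-d)^n)/d$. For a generic hypersurface $G$ of degree $d$, the formula of \cite{PP} reads
\begin{equation}\label{PPf}
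\chi(\PP^{n-1}\setminus\PP W)=e_n(d)-\int_{\PP W\setminus G}\nu\,d\chi.
\end{equation}

i) After multiplying by a linear space if $n<4$, write $W=\C^k\times W_0$ with $W_0\subset\C^4$, and likewise for $W'$. A conic function pulled back from $\C^4$ satisfies $\int_{\PP^{n-1}}\varphi=k\varphi(0)+\int_{\PP^3}\varphi$. By Lemma \ref{euler}, the numbers $\chi(\PP W_0)$ and $\int_{\PP W_0}\nu$ are the same for $W$ and $W'$. So is $A=\sum\mu_Z\deg Z$, where $Z$ runs over the two-dimensional components of the singular locus of $W_0$ and $\mu_Z>0$ is the generic value of $\nu$ on $Z$. Indeed, as in \cite{BFS}, $\deg Z$ is the order of the torsion of $H^2(Z\setminus\{0\};\Z)$, which is a local cohomology group of $\C^k\times Z$ at $0$. Applying \eqref{PPf} in $\PP^3$, we get $e_4(d)+dA=e_4(d')+d'A$. If $d>d'$, this gives
$$A=d^2+dd'+d'^2-4(d+d')+6\geq3d'^2-5d'+3>(d'-1)^2.$$
This is impossible, since $A$ is the total Milnor number of a reduced plane curve of degree $d'$.

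ii) We have $\nu(0)=1-d\,\chi(\PP^{n-1}\setminus\PP W)$. If $d'=1$, then $\nu(0)=0$, so $d=1$. If $d'=2$, then $\nu$ equals $(-1)^{n-k}$ on a cone homeomorphic to $\C^k$, with $k<n$, and vanishes elsewhere. This cone is linear \cite{P}. Now \eqref{PPf} gives $(d-1)^n=(d-1)^k$, and $d>1$. Hence $d=2$.
\end{proof}

Fix a homomorphism $\sigma\colon\overline\Lambda{}^{\times}\to\Q$ with $\sigma(T)=1$.

\begin{definition}
A conic complex $M$ over $\Lambda$ has \emph{slope} $q$ if $\sigma$ takes the value $q$ on all eigenvalues of the monodromy of its cohomology sheaves along the circles $e^{it}z$, $z\neq0$. We put
$$w(M)=-\int_{\PP^{n-1}}\chi(M_z)\,d\chi.$$
\end{definition}

With this sign, $w\geq0$ for perverse sheaves supported on finitely many lines through $0$.

\begin{lemma}\label{rigid}
Suppose that $M$ and $\psi_*M$ are conic, of slopes $q$ and $q'$. Then $w(M)=w(\psi_*M)$. If this number is not zero, then $q'=\pm q$.
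\end{lemma}

\begin{proof}
The first claim is Lemma \ref{euler}. Put $Z_0=\C^n\setminus\{0\}$. Obtain $Z_{i+1}$ by removing from $Z_i$ the points near which $Z_i$ is a topological manifold and the cohomology sheaves of $M|_{Z_i}$ are locally constant. By topological triviality along Whitney strata, the connected components $S$ of the sets $Z_i\setminus Z_{i+1}$ are finitely many locally closed algebraic cones, and so are the sets $\psi(S)$. If $w(M)\neq0$, there is an $S$ with $M|_S\neq0$ and $\chi(\PP S)\neq0$. By Lemma \ref{euler}, $\chi(\PP\psi(S))=\chi(\PP S)$.

Apply $\sigma$ to the determinant of a nonzero cohomology sheaf on $S$, and clear denominators. We get a class in $H^1(S;\Z)$ with values $Nq$ and $Nq'$ on the circles of $S$ and of $\psi(S)$, for some $N>0$. Let $\widetilde S$ be the associated $\Z$-covering. By symmetry, we may assume $q\neq0$. Then $\widetilde S$ is a $\C$-bundle over a covering of $\PP S$ of degree $N|q|$. So it has finite Betti numbers, and $\chi(\widetilde S)=N|q|\chi(\PP S)\neq0$. If $q'=0$, then $\widetilde S$ is a principal $\C^*$-bundle over a finite-dimensional complex, and the Gysin sequence gives $\chi(\widetilde S)=0$. Hence $q'\neq0$, and $\chi(\widetilde S)=N|q'|\chi(\PP S)$.
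\end{proof}

\section{Legendrian cycles}

Let $N$ be an algebraically constructible perverse sheaf over $\F_2$ on $\C^m\times\C^*$, with coordinates $(z,c)$, and let $\pi(z,c)=z$. As in \cite{GaL}, its \emph{Mellin transform} is
$$\Mel(N)=R\pi_!(N\otimes\cT)=R\pi_*(N\otimes\cT),$$
with scalars extended to $\Lambda$. The two direct images agree because the monodromies of the nearby cycles of $N$ at $c=0,\infty$ have roots of unity as eigenvalues. Since $\pi$ is affine, $\Mel$ is an exact functor of perverse sheaves. It commutes with $j_!$ and $Rj_*$, and hence with $j_{!*}$, for Zariski open inclusions $j$ in $\C^m$.

The covectors in the characteristic cycle of $N$ with nonzero $dc$-component are multiples of covectors $dc/c-\xi\cdot dz$. They define an effective $m$-dimensional cycle $\cL(N)$ in the space $\C^m\times\C^*\times\C^m$ of triples $(z,c,\xi)$, on which
\begin{equation}\label{contact}
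dc/c=\xi\cdot dz.
\end{equation}
The \emph{base} of a component of $\cL(N)$ is the closure of its projection to the $z$-space. By \eqref{acyclic}, $\Mel(N)$ is supported on the union of the bases.

A \emph{branch} is a germ of holomorphic map from a punctured disc to $\cL(N)$, meromorphic at the puncture. By \eqref{contact}, $c$ converges in $\C^*$ along a branch on which $z\to z_0$ and $|z-z_0||\xi|\to0$, or on which $z\to\infty$ and $|z||\xi|\to0$.

\begin{definition}
Let $k\in\{1,2\}$. The cycle $\cL(N)$ satisfies $(G_k)$ at $z_0\in\C^m$ if it has no branch with $z\to z_0$, $\xi\to\infty$ and $|c||\xi|^k\to0$.
\end{definition}

Clearly $(G_1)$ implies $(G_2)$. The next lemma is a form of Kashiwara's index theorem.

\begin{lemma}\label{index}
Suppose that $|z||\xi|\gtrsim1$ on $\cL(N)$ for large $|z|$. Then $H^*_c(\C^m,\Mel(N))\to H^*(\C^m,\Mel(N))$ is an isomorphism, $\cL(N)\cap\{\xi=0\}$ is finite, and
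$$\chi(\C^m,\Mel(N))=\cL(N)\cdot\{\xi=0\}.$$
\end{lemma}

\begin{proof}
On $\cL(N)\cap\{\xi=0\}$, $z$ is bounded and $c$ is locally constant, so this algebraic set is finite. Consider a semialgebraic arc in $\cL(N)$ with $z\to\infty$ and $\xi\in\C\bar z$. Along it $|d\log c|\geq|\xi|\,d|z|\gtrsim d|z|/|z|$, so $c$ does not converge in $\C^*$. Also, the covectors of $\ms(N)$ with zero $dc$-component project to a conic isotropic subset of $T^*\C^m$, for which $|z|^2$ has finitely many critical values. Hence, over compact subsets of $\C^*$, all large spheres are non-characteristic for $N$ relative to the function $c$.

It follows that the cone of $Rc_!N\to Rc_*N$ is locally constant, which gives the isomorphism by \eqref{acyclic}. It also follows that the vanishing cycles of $Rc_*N$ are those of $N$ at the points where $\xi=0$. Their dimensions are the local intersection numbers, and their total dimension is the Euler characteristic of $Rc_*N\otimes\cT$ on $\C^*$.
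\end{proof}

\begin{lemma}\label{zero}
Suppose that $\cL(N)\neq0$ satisfies $(G_2)$ everywhere. Suppose also that, for some $p>2$, we have $|c|(1+|z||\xi|)\gtrsim|z|^p$ on every branch with $z\to\infty$. Then Lemma \ref{index} applies, and $\chi(\C^m,\Mel(N))>0$.
\end{lemma}

\begin{proof}
On a branch with $z\to\infty$ we have $|z||\xi|\gtrsim1$, since otherwise $c$ would converge. By curve selection, Lemma \ref{index} applies. Moreover, $|c||\xi|^2\gtrsim|z|^{p-2}\to\infty$ on such a branch.

Consider the map $u=\sqrt c\,\xi$ from the double cover of $\cL(N)$ to $\C^m$. On a curve in a fibre of $u$, the function $z$ would be bounded, hence constant, and then $c$ and $\xi$ would be constant too. So $u$ has finite fibres and is dominant. Take a branch on which $u\to0$. Then $z$ converges, $\xi$ is bounded by $(G_2)$, and $c$ converges in $\C^*$. The limit is a point of $\cL(N)$ with $\xi=0$.
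\end{proof}

We say that $N$ is \emph{$q$-homogeneous}, where $q=a/b$ is in lowest terms and $b>0$, if $\ms(N)$ annihilates the orbits of the action $t(z,c)=(t^bz,t^ac)$. Then $N$ is locally constant along these orbits, and $z\cdot\xi=q$ on $\cL(N)$. The monodromy of $N\otimes\cT$ along the orbits is $T^a$ times an automorphism of finite order. Therefore $\Mel(N)$ is conic of slope $q$. If $q\neq0$, its stalk at $0$ vanishes by \eqref{acyclic}.

\begin{lemma}\label{positive}
Let $N$ be $q$-homogeneous with $\cL(N)\neq0$. Then $w(\Mel(N))>0$ in each of the following cases:
\begin{itemize}
\item[i)] $q>2$ and $(G_1)$ holds outside $0$;
\item[ii)] $m\geq3$, $(G_2)$ holds outside $0$, $(G_1)$ holds outside finitely many lines through $0$, and either $q>4$, or $q=4$ and some component has base $\C^m$.
\end{itemize}
\end{lemma}

\begin{proof}
Let $W$ be a component of $\cL(N)$, and let $L$ be a generic affine subspace of dimension $j\leq m-1$. Let $a_j=a_j(W)$ be the number of points of $W$ with $z\in L$ and $\xi|_L=0$. The group $GL_m$ acts transitively on $\{z\cdot\xi=q\}$, so by Kleiman's theorem this intersection, and those below, have the expected dimension. If the base of $W$ has dimension $e$, then $e\geq1$. By \eqref{contact}, the generic fibre of $W$ over its base consists of translates of the conormal space. Hence $a_{m-e}>0$.

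We claim that, along a divergent branch of $W$ with $z\in L$,
\begin{equation}\label{est}
\big|\xi|_L\big|\approx|\xi|\gtrsim|z|^{-1},\qquad |c||\xi|^k\gtrsim|z|^{q-k},
\end{equation}
provided $(G_k)$ holds at the nonzero points of the linear span of $L$. Rescale the branch by the action so that $z\to z_0\neq0$. Then $z_0$ lies in the span of $L$, and in the direction space of $L$ if the original branch has $z\to\infty$. If the rescaled $\xi$ is bounded, we are in the latter case, and \eqref{est} follows from $z_0\cdot\xi\to q$ and the convergence of $c$. If it is unbounded, the second estimate is $(G_k)$. For the first, note that by \eqref{contact} the limit directions of unbounded $\xi$ form an isotropic set. This set lies in the conormal bundles of a conic stratification, and generic linear subspaces are transverse to the strata outside $0$. The claim follows.

By \eqref{est}, Lemma \ref{index} applies to the non-characteristic restriction of $N$ to $L\times\C^*$, shifted by $j-m$. Decomposing $\PP^{m-1}$ into the affine cells of a generic flag, we obtain
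\begin{equation}\label{alt}
w(\Mel(N))=\sum_Wn_W\big(a_{m-1}(W)-a_{m-2}(W)+\cdots\pm a_0(W)\big),
\end{equation}
where $n_W>0$ is the multiplicity of $W$.

Now let $L$ have dimension $j+1\leq m-1$, and let $\ell$ be a generic affine function on $L$. On the curve of points of $W$ with $z\in L$ and $\xi|_L=s\,d\ell$ for some $s\in\C$, the function $\ell$ has degree $a_j$, and $s$ has $a_{j+1}$ zeros. By \eqref{est}, the rational function $cs^k$ has no zero at the punctures of the curve, and it has at least $(q-k)a_j$ poles. Hence
$$a_{j+1}\geq(q/k-1)\,a_j.$$

In case i) we take $k=1$. The sequence $(a_j)$ increases strictly from its first positive term, so each term of \eqref{alt} is positive. In case ii) the span of $L$ avoids the exceptional lines when $j+1\leq m-2$. So we take $k=1$ in all steps but the last, and $k=2$ in the last. If $q>4$, we conclude as before. If $q=4$, each term of \eqref{alt} is nonnegative, and a component with $a_0>0$ gives a positive term.
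\end{proof}

\section{Critical levels}

Let $n\geq3$, let $f$ be a polynomial on $\C^n$ with $f(0)=0$ and an isolated critical point at $0$, and let $X=f^{-1}(0)$.

A \emph{frame} is a pair $(a,\rho)$, where $a\in K^n$ and $\rho>0$ are infinitesimal. Its \emph{ball} is $\{|x-a|\lesssim\rho\}$. In a frame we put $F(z)=f(a+\rho z)$. We denote by $\|F\|$ the largest modulus of a coefficient of $F$, and by $\bar f$ the standard part of $F/\|F\|$. For $\delta>0$, let $\cG_\delta$ be the perverse sheaf obtained by Lemma \ref{limits} iii) from the graph $\{c=F(z)/\delta\}\subset\C^n\times\C^*$. Put $\cL_\delta=\cL(\cG_\delta)$. Thus $\cL_\delta$ is the limit of the variety $\{(z,F/\delta,dF/F)\}$. Up to rescaling and translation, these objects depend only on the ball and on the order of $\delta$.

\begin{definition}
An order $\delta$ is a \emph{critical level} of the frame if $\cL_\delta\neq0$. It is \emph{wide} if some component of $\cL_\delta$ has a base of dimension at least two.
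\end{definition}

For instance, $\|F\|$ is the largest critical level, and it has a component with base $\C^n$.

\begin{lemma}\label{chow}
Fix $a$. In each frame $(a,\rho)$ there are finitely many critical levels, and finitely many sets $\ms(\cG_\delta)$ up to rescaling $c$. Moreover, there are finitely many \emph{exceptional} orders of $\rho$ such that, on each interval of the complement:
\begin{itemize}
\item[i)] $\bar f$ is homogeneous, and $\|F\|$ is a monomial of exponent $\deg\bar f$;
\item[ii)] the critical levels are finitely many monomials $\delta=\kappa\rho^q$ which do not meet, and along each of them $\cL_\delta$ is constant up to rescaling and $\cG_\delta$ is $q$-homogeneous;
\item[iii)] if such a monomial is wide, its values at the infinitesimal endpoints of the interval are wide critical levels.
\end{itemize}
For $a=0$ there is no exceptional order, and the critical levels are powers $\rho^q$ with $q\geq m(f)$.
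\end{lemma}

\begin{proof}
Item i) follows from the Taylor expansion at $a$. The projectivized conormal varieties of the graphs, closed up in $\PP^n\times\PP^1\times\PP^n$, are the translates of one variety over $K$ by the torus action $(z,c,\xi)\mapsto(z/\rho,c/\delta,\rho\xi)$. This action multiplies the coefficients of the Chow form by characters $\rho^i\delta^j$, and the limit cycle is given by the coefficients of largest order. So the plane of orders $(\rho,\delta)$ is divided into finitely many polyhedral cells. On each cell the limit is constant up to the torus action, and it is invariant under the subtorus in the direction of the cell.

By \eqref{contact}, a nonzero $\cL_\delta$ is not invariant under rescaling $c$. So the critical levels lie on vertices and on edges $\delta=\kappa\rho^q$. A conic Lagrangian invariant under a group annihilates its orbits, which gives ii). The cycle of an edge is a limit of the cycle of each endpoint under a one-parameter subgroup. In such a limit, the dimension of the projection of a component to $\PP^n$ cannot increase, and components at infinity stay at infinity. This gives iii). For $a=0$, the Chow form has standard coefficients.
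\end{proof}

\begin{lemma}\label{min}
Let $z_0\in\C^n$, and suppose that $z_0$ is not the standard part of $-a/\rho$. There is a critical level $\delta$ such that $z_0$ lies in the base of a component of $\cL_\delta$ and $|F|+|dF|\gtrsim\delta$ on a standard neighbourhood of $z_0$. In particular, each $\cL_{\delta'}$ satisfies $(G_1)$ at $z_0$, unless $z_0$ lies in the base of a component of a lower level.
\end{lemma}

\begin{proof}
Let $\mu(t)>0$ be the minimum of $|F|+|dF|$ on $\{|z-z_0|\leq t\}$, for small $t$. It is semialgebraic, so it satisfies a nontrivial polynomial equation $\sum b_j(t)\mu^j=0$ over $K$. For all but finitely many standard $t$, we have $|b_j(t)|\approx\|b_j\|$. Hence $\mu(t)$ takes finitely many orders at standard $t$. Being monotone, it has a constant order $\delta$ for small standard $t$.

The limit of $\{(z,F/\delta,dF/\delta)\}$ is an $n$-dimensional variety of triples $(z,c,\eta)$, with $dc=\eta\cdot dz$. It has a component with points over every neighbourhood of $z_0$, and $(c,\eta)\neq0$ at all points near $z_0$. If $c$ vanished on this component, it would be a closed conic Lagrangian, and it would contain such points with $\eta=0$. So $c\not\equiv0$, and we get a component of $\cL_\delta$. Finally, if $\delta\gtrsim\delta'$, then $|c|(1+|\xi|)$ is bounded below on $\cL_{\delta'}$ near $z_0$.
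\end{proof}

Let $\cF$ be the extension by zero of $F^*\cT[n]$ from $\{F\neq0\}$. This is a sequence of complexes. We put $\cA=\lim\cF$ and $\cA_\delta=\Mel(\cG_\delta)$.

\begin{proposition}\label{split}
There is a canonical decomposition $\cA=\bigoplus_\delta\cA_\delta$ over the critical levels. The summand $\cA_\delta$ is the limit of the extension by zero of $\cF$ from any band $\{\gamma_1<|F|<\gamma_2\}$ with non-critical ends which contains $\delta$ and no other critical level.
\end{proposition}

\begin{proof}
At a finite point where $F\neq0$ and $|F|$ has non-critical order, $dF/F$ is infinite. By Lemma \ref{chow}, the limit directions of $dF$ at such points, together with the limit conormal variety of $X$, lie in one conic isotropic algebraic set. Small standard spheres centred at a given $z_0$ are non-characteristic for this set. Let $U$ be the closed ball bounded by such a sphere. By overspill and Ehresmann's theorem, there is a standard $C$ such that
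\begin{equation}\label{fib}
F|_U\ \text{is a fibration over}\ \{c\neq0\}\setminus\textstyle\bigcup_\delta\{\delta/C<|c|<C\delta\}.
\end{equation}
By \eqref{acyclic}, the restriction of $\cF$ to a non-critical level $\{|F|=\gamma\}$ has zero limit. So $\cA$ is the direct sum of the limits over the bands between such levels. For the same reason, a band can be shrunk to $\{\delta/C<|F|<C\delta\}$ without changing the cohomology over $U$. The direct limit over standard $C$ of the limits over these smaller bands is $R\pi_!(\cG_\delta\otimes\cT)$.
\end{proof}

We denote by $P_\delta$ the projection of $\cA$ onto $\cA_\delta$. It is zero if $\delta$ is not critical.

\begin{proposition}\label{formula}
Suppose that $\rho\ll|a|$ and that $\rho$ is not exceptional. Let $q_\delta$ be the slope of $\cA_\delta$. Then the stalk $\cA|_0$ of $\cA$ at the origin satisfies
$$\chi(\cA|_0)=(-1)^n+\sum_\delta q_\delta\,w(\cA_\delta).$$
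\end{proposition}

\begin{proof}
Let $U$ be a small standard ball centred at $0$, and let $e(c)=\chi(U\cap F^{-1}(c))$. Then $\chi(\cA|_0)=(-1)^n(1-e(0))$. Since $X$ is smooth in the ball of the frame, \eqref{fib} extends over $c=0$. Also, $e(c)=0$ for large $c$. So $e(0)$ is the sum over $\delta$ of the jumps $e(\delta/C)-e(C\delta)$, where $C$ is large and standard. Such a jump equals $(-1)^nJ$, where
$$J=\chi(U\times\{1/C\},\cG_\delta)-\chi(U\times\{C\},\cG_\delta).$$
It remains to show that $J=-q\,w(\cA_\delta)$, where $q=q_\delta$.

If $q=0$, both terms of $J$ are Euler characteristics of generic stalks along $\{0\}\times\C^*$, so $J=0$. Otherwise, the action moves the two balls to a very large and a very small ball in $\{c=1\}$. Hence
$$J=\operatorname{sign}(q)\int_{(\C^n\setminus\{0\})\times\{1\}}\chi(\cG_\delta)\,d\chi.$$
Write $q=k/l$ in lowest terms, with $l>0$, and let $v\neq0$. The Euler characteristic of the stalk of $\cG_\delta$ at $(tv,c)$ depends only on $c^l/t^k$. This function has degree $|k|$ on $\{c=1\}$ and degree $l$ on $\{t=1\}$. Therefore the integral over $\C^*v\times\{1\}$ is $|q|$ times the integral over $\{v\}\times\C^*$, which is $\chi((\cA_\delta)_v)$. Integration over $\PP^{n-1}$ finishes the proof.
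\end{proof}

Finally, we need Halupczok's t-stratifications \cite[Theorems 1.1 and 4.12]{H}. The field $K$ is valued by orders. Consider the map which sends $x$ to the leading terms of $f(x),\partial_1f(x),\dots,\partial_nf(x)$, that is, to their classes modulo factors infinitely close to $1$. His theorem gives sets $S_0\subset S_1\subset\cdots$ in $K^n$, definable over $\C$, with $\dim S_k\leq k$, and with the following property. On any valuative ball, open or closed, which misses $S_{k-1}$, the above map becomes invariant under translation by a $k$-dimensional subspace after a change of variables $\phi$ satisfying $|\phi(x)-\phi(y)-(x-y)|\ll|x-y|$.

In every frame inside the ball, $\phi$ induces a translation on standard parts. We conclude:
\begin{itemize}
\item[(T)] Given a ball which misses $S_{k-1}$, there is a $k$-dimensional subspace $V\subset\C^n$ such that, in every frame inside this ball, $\bar f$, the sets $\ms(\cG_\delta)$ and the limit conormal variety of $X$ are invariant under $V$.
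\end{itemize}
These conic Lagrangians then annihilate $V$, so $\cG_\delta$ and $\cA_\delta$ are pulled back from the quotient by $V$. Notice that $S_0$ consists of standard points.

\section{Main results}

Consider the following statement, which is true for $m=4$ by Lemma \ref{degree}.
\begin{itemize}
\item[$(C_m)$] Two irreducible hypersurface cones in any $\C^n$, each invariant under translation by a subspace of codimension at most $m$, have the same degree if a bi-Lipschitz homeomorphism of $\C^n$ fixing $0$ maps one onto the other.
\end{itemize}

\begin{theorem}\label{main}
Assume $(C_m)$. Put $m^*=m+1$ if $m$ is even, and $m^*=m$ if $m$ is odd. Let $f,g,h$ be as in Theorem \ref{thmA}, with $n\geq3$. If $n\leq m^*+2$, then $m(f)=m(g)$. If $n\leq m^*+1$, then $|g\circ h|\approx|f|$ near $0$.
\end{theorem}

The following example shows the path that the proof takes.

\begin{example}
Let $f=x^3+y^3+t^7$. The frame $(0,r)$ has two critical levels: $r^3$, with base $\C^3$, and $r^7$, with base the $t$-axis. A summand supported on a line has $w\neq0$, so the exponent $7$ is preserved by $h$. With centre $(0,0,r)$ and radius $r^{7/3}\ll\rho\ll r$, the lowest wide level is $\rho^3$. Its exponent is larger than $2$, so Lemmas \ref{positive} and \ref{rigid} control it. At $\rho=r^{7/3}$ we see $\bar f=x^3+y^3+1$, whose critical points account for the level $r^7$. Thus the multiplicity is tied to the exponent $7$ by a chain of balls along which $|f|$ and $|g\circ h|$ can be compared.
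\end{example}

By finite determinacy, we may assume that $f$ and $g$ are polynomials. Objects attached to $g$ and to the frame $(h(a),\rho)$ carry a prime, except for $G(z)=g(h(a)+\rho z)$ and $\bar g$.

Since $n\geq3$, the local complement of $X$ has first homology $\Z$. Replacing $g(x)$ by $\overline{g(\bar x)}$ and $h$ by its conjugate if necessary, we may assume that $f$ and $g\circ h$ have the same winding numbers. Thus $f^*\cT\cong(g\circ h)^*\cT$.

In each frame, the standard part of $z\mapsto(h(a+\rho z)-h(a))/\rho$ is a bi-Lipschitz homeomorphism $\psi$ of $\C^n$ fixing $0$. It identifies $\cA$ with $\cA'$. It maps $\bar f^{-1}(0)$ onto $\bar g^{-1}(0)$ and matches their irreducible components. It also preserves the multiplicities of the components, since these are winding numbers of meridians.

Let $D(a,\rho)$ be the order of $\|F\|/\|G\|$. It depends only on the ball. As a function of $\rho$, it is continuous and piecewise monomial, with exponent
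$$\Delta=\deg\bar f-\deg\bar g.$$
For $a\notin X$ and small $\rho$, it is the order of $|f(a)/g(h(a))|$. Call a frame \emph{$k$-regular} if its ball misses $S_{k-1}\cup h^{-1}(S'_{k-1})$, and consider the property
\begin{itemize}
\item[$(B_k)$] for each $a$, $D(a,\rho)$ is constant on the set of $\rho$ for which $(a,\rho)$ is $k$-regular.
\end{itemize}
By (T) and Lemma \ref{chow} i),
\begin{equation}\label{start}
(C_m)\ \text{ implies }\ (B_k)\ \text{ for all }\ k\geq\max\{1,n-m\}.
\end{equation}

\begin{lemma}\label{match}
Assume $(B_{k+1})$. In any frame, put $\delta'=\delta/D(a,\rho)$. Then $\cA_\delta$ has a direct summand $\cA^\natural_\delta$ which $P'_{\delta'}$ maps isomorphically onto a direct summand of $\cA'_{\delta'}$, and the two complementary summands have supports of dimension at most $k$. For fixed $a$ and all but finitely many orders of $\rho$, the slopes $q$ of $\cA_\delta$ and $q'$ of $\cA'_{\delta'}$ satisfy $q-q'=\Delta$ whenever $\cA^\natural_\delta\neq0$.
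\end{lemma}

\begin{proof}
In the frame, the standard parts of the points of $S_k\cup h^{-1}(S'_k)$ lie in a set $\Xi=Z\cup\psi^{-1}(Z')$, where $Z$ and $Z'$ are algebraic of dimension at most $k$. Let $x\notin X$ be a point of the ball whose standard part, in the frame, is outside $\Xi$. All frames $(x,\rho')$ with $\rho'\ll\rho$ are $(k+1)$-regular, so $|f(x)|\approx D(a,\rho)|g(h(x))|$. Hence, locally outside $\Xi$, the bands of Proposition \ref{split} for $f$ and for $g$ contain each other after their ends are changed by standard factors. Thus $P_\delta=P'_{\delta'}$ outside $\Xi$.

The algebra of endomorphisms of $\cA_\delta$ is finite-dimensional. Let $\cA^\natural_\delta$ be the Fitting summand on which $P_\delta P'_{\delta'}$ is invertible. The two complementary summands are constructible and supported in $\Xi$, which has topological dimension at most $2k$. For the last claim, note that $\delta/D$ is a monomial of exponent $q-\Delta$, and that two distinct monomials agree at one order at most.
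\end{proof}

\begin{lemma}\label{parity}
If $k\geq1$ and $n-k$ is odd, then $(B_{k+1})$ implies $(B_k)$.
\end{lemma}

\begin{proof}
Suppose that $(B_k)$ fails. Then there is a $k$-regular frame with $\Delta\neq0$ whose radius avoids the finitely many orders excluded in Lemmas \ref{chow} and \ref{match}. Let $V$ be given by (T). The complement of $\cA_\delta^\natural$ in $\cA_\delta$ is conic and pulled back from $\C^n/V$, and its support has dimension at most $k$. So it is a constant sheaf on $V$, placed in degree $-k$. In particular, it vanishes unless $q_\delta=0$. The same holds for $g$. Proposition \ref{formula}, applied to $f$ and to $g$, now gives
$$\sum_\delta q_\delta\,w(\cA^\natural_\delta)=\chi(\cA|_0)-(-1)^n=\sum_\delta q'_{\delta'}\,w(\cA^\natural_\delta).$$
If $w(\cA^\natural_\delta)\neq0$, then $q'_{\delta'}=-q_\delta$, by Lemma \ref{rigid} and because $\Delta\neq0$. So the two sums are both equal and opposite, and $\chi(\cA|_0)=(-1)^n$.

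On the other hand, each nonzero $\cA^\natural_\delta$ has a nonzero slope for $f$ or for $g$, so its stalk at $0$ vanishes. Hence $\cA|_0$ is concentrated in degree $-k$, and $(-1)^k\chi(\cA|_0)\geq0$. This contradicts the parity of $n-k$.
\end{proof}

\begin{lemma}\label{descent}
$(B_2)$ implies $m(f)=m(g)$.
\end{lemma}

\begin{proof}
Suppose that $d=m(f)>d'=m(g)$. Fix an infinitesimal $r>0$. In the frame $(0,r)$, the polynomials $\bar f$ and $\bar g$ are multiples of the initial forms, and $D(0,r)=r^{d-d'}$. By Lemma \ref{degree} ii), we have $d'\geq3$, so $d\geq4$.

Let $\lambda(a,\rho)$ be the lowest wide critical level of $f$ in the frame $(a,\rho)$. Write $\lambda(0,r)=r^q$, so that $q\geq d$. We use Lemma \ref{match} with $k=1$, together with the following remark.

\smallskip
$(*)$ Let $\delta$ be a wide level, and let $j$ be the inclusion of the complement of the support of $\cA_\delta/\cA_\delta^\natural$. Put $N=j_{!*}j^*\cG_\delta$. Then $\cL(N)\leq\cL_\delta$, and $\cL(N)$ contains every component of $\cL_\delta$ whose base has dimension at least two. Moreover, $\Mel(N)=j_{!*}j^*\cA_\delta^\natural$ is a subquotient of $\cA^\natural_\delta$, and the remaining constituents of $\cA^\natural_\delta$ have supports of dimension at most one.

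\medskip
\noindent\emph{Step 1. In the frame $(0,r)$, the cycle $\cL_{r^q}$ fails $(G_2)$ at some $v\neq0$.}

By Lemma \ref{min}, it satisfies $(G_1)$ outside finitely many lines. If $q=4$, then $q=d$, and there is a component with base $\C^n$. So, if $(G_2)$ held outside $0$, Lemma \ref{positive} ii) and $(*)$ would give $w(\cA^\natural_{r^q})>0$. The two slopes of this summand are $q$ and $q-d+d'$, which are positive and different. This contradicts Lemma \ref{rigid}.

\smallskip
Let $V$ be the line given by (T) for the ball $\Omega=\{|x-rv|\ll r\}$. Choose a standard linear hyperplane $E_0$ transverse to both $v$ and $V$, and put $E=rv+E_0$, regarded over $K$. In frames inside $\Omega$, we identify $\C^n/V$ with $E_0$. Let $\mathcal C$ be the finite set of isolated critical points of $f|_E$ in $\Omega\setminus X$.

\medskip
\noindent\emph{Step 2. Let $(b,\rho)$ be either $(rv,r)$, or a frame inside $\Omega$ with $b\in E$. Put $\delta=\lambda(b,\rho)$. Suppose that $\cL_\delta$ fails $(G_2)$ at $z_0\in E_0$, where $z_0=0$ in the first case. Then there are $a\in\mathcal C$ with $|a-b-\rho z_0|\ll\rho$, and $p>2$, such that $\lambda(a,\rho\varepsilon)=\delta\varepsilon^p$ for slow $\varepsilon$.}

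By Lemma \ref{min}, $z_0$ lies in the base of a component of a lower level. Every such base is a line transverse to $E_0$. The fibre of the component over $z_0$ consists of finitely many affine hyperplanes of covectors, each defined by prescribing the value on that line. So the cycle of the lower level meets $\{z\in E_0,\ \xi|_{E_0}=0\}$ in isolated points over $z_0$. This proper intersection persists, which gives $a$.

Take a branch violating $(G_2)$. Using homogeneity in the first case, and translation along $V$ in the second, we may assume that $z\in E_0$ on the branch. Put $\varepsilon=|z-z_0|$. Since $c\to0$, \eqref{contact} shows that $z$ is not constant and that $\varepsilon|\xi|\gtrsim1$. Therefore
$$|c|(1+\varepsilon|\xi|)\lesssim\varepsilon^2|c||\xi|^2\approx\varepsilon^{p_0}\quad\text{for some }p_0>2.$$
By overspill, for slow $\varepsilon$ the frame $(a,\rho\varepsilon)$ contains a point, with standard part in $E_0\setminus\{0\}$, at which $|F|+|dF|\lesssim\delta\varepsilon^{p_0}$. In this frame all bases are conic and $V$-invariant, so a base through that point has dimension at least two. Lemma \ref{min} gives $\lambda(a,\rho\varepsilon)\lesssim\delta\varepsilon^{p_0}$. By Lemma \ref{chow} ii) and iii), $\lambda(a,\rho\varepsilon)=\kappa\varepsilon^p$ with $\kappa\gtrsim\delta$. Now apply \eqref{slow}.

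\medskip
\noindent\emph{Step 3. Let $a\in\mathcal C$, and suppose that $\lambda(a,\rho)=\delta_1(\rho/\rho_1)^p$, with $p>2$, on an interval $\rho_1\ll\rho\ll\rho_0\lesssim r$ without exceptional orders. Then:}
\begin{itemize}
\item[i)] $D(a,\rho_1)\lesssim D(a,\rho_0)$;
\item[ii)] \emph{$\lambda(a,\rho_1)=\delta_1$, and in the frame $(a,\rho_1)$ we have $|c|(1+|z||\xi|)\gtrsim|z|^p$ on every branch of $\cL_{\delta_1}$ with $z\to\infty$ in $E_0$.}
\end{itemize}

Let $\rho$ be in the interval, outside a finite set of orders, and let $\delta=\lambda(a,\rho)$. The levels below $\delta$ have base $V$, so $\cL_\delta$ satisfies $(G_1)$ outside $V$. Since $p\neq0$, the stalks of $\cA_\delta$ along $V$ vanish. Hence $\cA_\delta=\cA_\delta^\natural$, and Lemma \ref{positive} i), applied on $\C^n/V$, gives $w(\cA_\delta)\neq0$. By Lemma \ref{rigid}, $\Delta$ is $0$ or $2p$. In both cases $\Delta\geq0$, which proves i).

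For ii), let $\tilde\delta\lesssim\delta_1$ be a critical level of $(a,\rho_1)$. Take a branch of $\cL_{\tilde\delta}$ with $z\to\infty$ in $E_0$, and write $|c|(1+|z||\xi|)\approx|z|^{\tilde p}$ on it. As in Step 2, Lemma \ref{min} in the frame $(a,\rho_1/\varepsilon)$ gives $\delta_1\varepsilon^{-p}\lesssim\tilde\delta\varepsilon^{-\tilde p}$ for slow $\varepsilon$. By \eqref{slow}, $\tilde\delta\approx\delta_1$ and $\tilde p\geq p$. Every wide level has such a branch, and $\delta_1$ is wide by Lemma \ref{chow} iii). This proves ii).

\medskip
\noindent\emph{Step 4. The descent.}

The frame $(rv,r)$ is a translate of $(0,r)$, so Step 2 applies to it. Keep the resulting centre $a$, and decrease the radius to the next exceptional order. Such an order exists, because $\lambda(a,\rho)$ is the constant $|f(a)|$ for small $\rho$. If the lowest wide level of the new frame fails $(G_2)$ somewhere, apply Step 2 again, and continue in this way. The radii decrease strictly within a finite set, so the process stops.

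It stops at a frame $(a,\rho_*)$ inside $\Omega$, with $a\in E$. By Step 3, the level $\delta_*=\lambda(a,\rho_*)$ satisfies the hypotheses of Lemma \ref{zero} on $E_0$, and
\begin{equation}\label{end}
\delta_*\ll r^q,\qquad D(a,\rho_*)\lesssim r^{d-d'}\ll1.
\end{equation}
Put $\delta'_*=\delta_*/D(a,\rho_*)$. We use $(*)$ on $E_0$, where the remaining constituents are skyscraper sheaves. By Lemma \ref{zero}, the perverse sheaf $\cA^\natural_{\delta_*}|_{E_0}[-1]$ has positive Euler characteristic. So there is a class $\alpha\neq0$ in $H^*(\C^n,\cA^\natural_{\delta_*})$. It satisfies $P'_{\delta'_*}P_{\delta_*}\alpha\neq0$. By Lemma \ref{index}, $\alpha|_{E_0}$ comes from a class with compact support.

\medskip
\noindent\emph{Step 5. Return to the origin.}

Write $\cA^{\circ}$ for the sheaf $\cA$ of the frame $(0,r)$. Let $Q$ be a standard ball, large enough that $Q$ and $Q\cap E_0$ compute the cohomology of $\cA$ in the frame $(a,\rho_*)$. Since the ball of this frame lies in $\Omega$, there is a restriction map
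$$H^*(\cA^\circ|_v)\longrightarrow H^*(Q,\cA).$$
It commutes with all the projections $P_\delta$ and $P'_{\delta'}$, because the same bands can be used in both frames.

The class $\alpha$ is in its image. Indeed, the limit conormal variety of $X$ annihilates $V$ in the small frame. In the large frame it is homogeneous, so at the point $v$ it annihilates $v$. By Lemma \ref{limits} ii), both groups can therefore be computed from the restriction of $\cF$ to $E$. There, $\alpha$ is represented by a sequence of classes with supports in a fixed ball of the small frame, and these classes extend by zero to $E$.

Consequently, $P'_{\delta'_*}P_{\delta_*}$ is nonzero on $H^*(\cA^\circ|_v)$. So $\delta_*=r^{q_*}$ and $\delta'_*=r^{q'_*}$ are critical levels of $(0,r)$, for $f$ and $g$ respectively. By \eqref{end}, $q_*>q'_*>0$, and $\delta_*$ is not wide. Thus $\cA^\circ_{\delta_*}$ is supported on finitely many lines, one of which is $\C v$. Its image under $\psi$ is a direct summand of the conic complex attached to $g$, so $\psi(\C v)$ is also a complex line. The circles of these two punctured lines correspond up to homotopy and orientation, and $P'_{\delta'_*}P_{\delta_*}$ commutes with the monodromy along them. Hence $q_*=\pm q'_*$, a contradiction.
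\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
By \eqref{start} and Lemma \ref{parity}, $(B_k)$ holds for all $k\geq\max\{1,n-m^*\}$. If $n\leq m^*+2$, then $(B_2)$ holds, and Lemma \ref{descent} gives $m(f)=m(g)$.

If $n\leq m^*+1$, then $(B_1)$ holds as well. Let $x\notin X$ be infinitesimal. The frames $(x,\rho)$ with $\rho\ll|x|$ are $1$-regular, so
$$|f(x)/g(h(x))|\approx D(x,|x|)=D(0,|x|)=|x|^{m(f)-m(g)}=1.$$
Thus the ratio tends neither to $0$ nor to $\infty$ along any sequence converging to the origin.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmA}]
For $n\leq2$, the multiplicity is known to be an embedded topological invariant of reduced hypersurfaces (see \cite{Z}). For $n\geq3$, apply Theorem \ref{main} with $m=4$ and $m^*=5$.
\end{proof}

Here, as usual for hypersurface singularities, it is understood that $n\geq2$, so that $f$ and $g$ are reduced. In fact, it is enough to assume that one of the two singularities is isolated.

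\begin{corollary}
Let $X$ and $Y$ be reduced hypersurface germs in $(\C^n,0)$ which are ambient bi-Lipschitz equivalent, and suppose that $X$ has an isolated singularity. If $n\leq7$, they have the same multiplicity. If $3\leq n\leq6$, they also have the same log canonical threshold.
\end{corollary}

\begin{proof}
Bi-Lipschitz homeomorphisms preserve smooth points \cite{S16}, so $Y$ has an isolated singularity and Theorem \ref{thmA} applies. By its item ii), $|f|^{-2s}$ is integrable near $0$ if and only if $|g|^{-2s}$ is.
\end{proof}

We do not settle the conjecture for $n\geq8$, or for non-isolated singularities. The last example shows why the parity argument cannot be repeated.

\begin{example}
Suppose that, in a frame with $n=6+k$, we have $F=z_1z_2+z_3z_4+z_5z_6-\epsilon$, where $\epsilon\neq0$ is infinitesimal. The critical levels are $1$ and $|\epsilon|$. The first has slope $2$ and $w=0$, since the complement of a smooth quadric in $\PP^5$ has Euler characteristic zero. The second gives a constant sheaf of rank one on $\C^k$, of slope $0$. So Lemma \ref{rigid} says nothing about the degree of $\bar f$, and Proposition \ref{formula} gives no contradiction. To prove $(B_{n-6})$, one would have to control all frames which behave like this one.
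\end{example}

\begin{thebibliography}{99}

\bibitem{BBD} A. Beilinson, J. Bernstein and P. Deligne, \emph{Faisceaux pervers}, Ast\'erisque 100 (1982).

\bibitem{BFSV} L. Birbrair, A. Fernandes, J. E. Sampaio and M. Verbitsky, \emph{Multiplicity of singularities is not a bi-Lipschitz invariant}, Math. Ann. 377 (2020), 115--121.

\bibitem{FMS} A. Fernandes, D. L. Medeiros and J. E. Sampaio, \emph{The weights of Brieskorn--Pham singularities are abstract bi-Lipschitz invariants}, arXiv:2612.17798.

\bibitem{FS} A. Fernandes and J. E. Sampaio, \emph{Multiplicity of analytic hypersurface singularities under bi-Lipschitz homeomorphisms}, J. Topol. 9 (2016), 927--933.

\bibitem{FSS} A. Fernandes, J. E. Sampaio and J. P. Silva, \emph{H\"older equivalence of complex analytic curve singularities}, arXiv:1704.00755.

\bibitem{BFS} J. Fern\'andez de Bobadilla, A. Fernandes and J. E. Sampaio, \emph{Multiplicity and degree as bi-Lipschitz invariants for complex sets}, J. Topol. 11 (2018), 958--966.

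\bibitem{GaL} O. Gabber and F. Loeser, \emph{Faisceaux pervers $\ell$-adiques sur un tore}, Duke Math. J. 83 (1996), 501--606.

\bibitem{GL} Y.-N. Gau and J. Lipman, \emph{Differential invariance of multiplicity on analytic varieties}, Invent. Math. 73 (1983), 165--188.

\bibitem{GM} M. Goresky and R. MacPherson, \emph{Intersection homology II}, Invent. Math. 72 (1983), 77--129.

\bibitem{H} I. Halupczok, \emph{Non-Archimedean Whitney stratifications}, Proc. London Math. Soc. 109 (2014), 1304--1362.

\bibitem{KS} M. Kashiwara and P. Schapira, \emph{Sheaves on Manifolds}, Springer, 1990.

\bibitem{Le} L\^e D. T., \emph{Topologie des singularit\'es des hypersurfaces complexes}, Ast\'erisque 7--8 (1973), 171--182.

\bibitem{OAI} OpenAI, \emph{Ambiently homeomorphic isolated hypersurface germs in $\C^4$ with multiplicities four and five}, preprint (2026), github.com/openai/math.

\bibitem{PP} A. Parusi\'nski and P. Pragacz, \emph{A formula for the Euler characteristic of singular hypersurfaces}, J. Algebraic Geom. 4 (1995), 337--351.

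\bibitem{PT} F. Pham and B. Teissier, \emph{Fractions lipschitziennes d'une alg\`ebre analytique complexe et saturation de Zariski}, \'Ecole Polytechnique, 1969.

\bibitem{P} D. Prill, \emph{Cones in complex affine space are topologically singular}, Proc. Amer. Math. Soc. 18 (1967), 178--182.

\bibitem{RT} J.-J. Risler and D. Trotman, \emph{Bi-Lipschitz invariance of the multiplicity}, Bull. London Math. Soc. 29 (1997), 200--204.

\bibitem{S16} J. E. Sampaio, \emph{Bi-Lipschitz homeomorphic subanalytic sets have bi-Lipschitz homeomorphic tangent cones}, Selecta Math. 22 (2016), 553--559.

\bibitem{S26} J. E. Sampaio, \emph{The metric Zariski multiplicity conjecture in dimension 4}, arXiv:2610.41954.

\bibitem{T73} B. Teissier, \emph{Cycles \'evanescents, sections planes et conditions de Whitney}, Ast\'erisque 7--8 (1973), 285--362.

\bibitem{T77} B. Teissier, \emph{Vari\'et\'es polaires I}, Invent. Math. 40 (1977), 267--292.

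\bibitem{Z} O. Zariski, \emph{Some open questions in the theory of singularities}, Bull. Amer. Math. Soc. 77 (1971), 481--491.

\end{thebibliography}

\end{document}
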